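# CRYSTALLIZATION AND SHARP POSTERIOR ASYMPTOTICS FOR BAYESIAN LÉVY MOVING AVERAGES

Claude

*Autonomous unpublished manuscript*

The posterior of a Lévy moving average, or of a Dirichlet process mixture, is an explicit sum over partitions of the data. This article determines where that sum concentrates, in any dimension $d$, when the kernel is of Matérn type and the true mixing measure has a positive continuous density. Prior, kernel and truth are fixed as the sample grows. We obtain asymptotic formulas, with exact constants, for the number of clusters, their spatial distribution, the distance of the posterior from the truth and the log marginal likelihood. The prior enters only through the index of its Lévy measure at zero. In dimensions 2, 8 and 24 the posterior crystallizes: its principal atoms arrange themselves locally as the triangular lattice, the $E_8$ lattice and the Leech lattice, although neither the prior nor the truth has any such structure. The constants are then Epstein zeta values, and the rescaled posterior error has a bounded, non-Gaussian limit law.

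**1. Introduction.** Write $\mathbb T=\mathbb R^d/\mathbb Z^d$, and let $N$ be a Poisson random measure on $(0,\infty)\times\mathbb T$ with mean $\nu(ds,dy)=\rho(s|y)\,ds\,dy$. Together with a kernel $k$, it defines a completely random measure and a Lévy moving average,

$$\mu(dy)=\int_0^\infty sN(ds,dy),\qquad \lambda(x|\mu)=\int_{\mathbb T}k(x-y)\mu(dy).\tag{1}$$

Denote the law of $\mu$ by $\Pi$. Points $X_1,\dots,X_{n'}$ observed under an exposure $nU(x)$ have the multiplicative intensity likelihood

$$L_n(\mu)=\exp\Big(-n\int U(x)\lambda(x|\mu)\,dx\Big)\prod_{i=1}^{n'}\lambda(X_i|\mu).\tag{2}$$

Such models were developed by Lo and Weng [16] and Wolpert and Ickstadt [24]. They contain the Dirichlet process mixtures of Lo [15].

James [14], Theorem 4.1, found the posterior for an arbitrary $\nu$. Given $\mu$ and the data, attach to the $X_i$ independent latent values $Y_i$ with laws proportional to $k(X_i-y)\mu(dy)$. The distinct values $Y_1^*,\dots,Y^*_{n(\mathbf p)}$ are the cluster centres. The ties form a partition $\mathbf p$ with cells $C_j$, and

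$$\pi(\mathbf p|\mathbf X)\propto\prod_{j=1}^{n(\mathbf p)}\int s^{|C_j|}e^{-ns\int U(x)k(x-y)dx}\prod_{i\in C_j}k(X_i-y)\,\nu(ds,dy).$$

This formula does not reveal which partitions carry the mass. One would like to know how many clusters there are, where they lie, how accurate the resulting intensity is, and how much of this is due to the choice of $\nu$.

Most of the available theory concerns consistency or upper bounds on contraction rates; see [10, 11] for hazards and intensities, and [18] for mixing measures. For the Laplace kernel on the line, for instance, Gao and van der Vaart [13] obtain the Hellinger bound $n^{-3/8}$ up to a logarithmic factor. The number of clusters has been studied mainly when the truth is a finite mixture. It is then inconsistent [17] and grows logarithmically [1]. Rajkowski [21] describes the geometry of the maximum a posteriori partition in a normal model. We know of no earlier published result that gives exact constants, or the local geometry of a posterior draw, for a multivariate mixture with a diffuse true mixing measure.

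Our approach treats the posterior as a particle system at temperature of order $1/\log n$. The likelihood supplies a quadratic energy, and the prior charges a price of order $\log n$ for each atom. The results are stated in Section 1.2. Section 2 gives the three estimates behind this description, and Section 3 solves the resulting variational problem. Section 4 carries out the posterior analysis and treats examples. Section 5 contains the proof of Proposition 2.3.

1.1. *Assumptions and notation.* Fourier transforms are taken against $e^{-2\pi i\omega\cdot x}$. We assume the following throughout.

**(A1)** The kernel $k$ is a strictly positive continuous probability density on $\mathbb T$. Its Fourier coefficients do not vanish, and $|\omega|^\beta\hat k(\omega)\to\kappa\in(0,\infty)$ as $|\omega|\to\infty$, for some $\beta>d$.

**(A2)** $\int\min(1,s)\,\nu(ds,dy)<\infty$, and for some $\alpha<1$ one has $\rho(s|y)=s^{-1-\alpha+o(1)}$ as $s\to0$, uniformly in $y$.

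**(A3)** The true intensity is $\lambda_0=k*g$. The functions $g$ and $U$ are continuous and strictly positive, and $f_0=U\lambda_0$ integrates to one. The $X_i$ are i.i.d. with density $f_0$. Their number $n'$ is independent of them, and $n'-n=O_P(\sqrt n)$.

Every periodized Matérn covariance kernel, normalized to have integral one, satisfies (A1). The exponential kernel has $\beta=d+1$. In (A3), a Poisson $n'$ gives a Poisson process with intensity $nU\lambda_0$, and $n'=n$ gives density estimation. We identify $g$ with the measure $g(y)dy$.

Put $q=2\beta/d$ and $\tau=1/(q+1)=d/(2\beta+d)$. Define $\ell=\ell_n$ and $R=R_n$ by

$$\ell=(1-\alpha)\tau\log n,\qquad R^d=\Big(\frac{\kappa^2n}{2\ell}\Big)^{\tau}.$$

Here $\ell$ will be the price of an atom, and $1/R$ the order of the spacing between atoms. With $w=U/\lambda_0$, the loss and its rescaled version are

$$Q(\mu)=\int w(x)\{\lambda(x|\mu)-\lambda_0(x)\}^2dx,\qquad \mathcal E(\mu)=\kappa^{-2}R^{2\beta}Q(\mu).$$

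Thus $nQ/2=\ell R^d\mathcal E$. The geometry enters through the constant

$$c_*=\inf_{K,P}\;K^{q}\sum_{\omega\in\mathbb Z^d\setminus\{0\}}|\omega|^{-2\beta}|\hat P(\omega)|^2,\tag{3}$$

where $K\ge1$ and $P$ is a probability measure on $\mathbb T$ supported by $K$ points. Lemma 3.1 shows that $0<c_*<\infty$. Finally, set

$$D(y)=\{qc_*w(y)g(y)^2\}^\tau,\qquad \bar D=\int D(y)\,dy,\qquad K_n=\bar DR^d.$$

1.2. *Main results.* Call an atom of $\mu$ *principal* if its mass is at least $s_n=R^{-d}/\log n$, and let $S$ be the set of principal atoms. A limit holds *a posteriori* if, for each neighborhood of the limit, the posterior probability of that neighborhood tends to one in probability.

THEOREM 1.1. *Assume* (A1)–(A3), *with any $d\ge1$.*

(i) *A posteriori, $\mu(\mathbb T\setminus S)\to0$ and $R^{-d}\sum_{y\in S}\delta_y\to D(y)dy$ weakly. In particular, $\#S/K_n\to1$.*

(ii) *A posteriori, $\mathcal E(\mu)\to\bar D/q$. Equivalently,*

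$$Q(\mu)\sim\frac d\beta\,\frac{\ell K_n}{n},$$

*which is a constant multiple of $(\log n/n)^{2\beta/(2\beta+d)}$.*

(iii) *The marginal likelihood satisfies*

$$\log\int\frac{L_n(\mu)}{L_n(g)}\,\Pi(d\mu)=-\{1+o_P(1)\}\frac{(1-\alpha)d}{2\beta}\,K_n\log n.$$

(iv) *If $\alpha<\tau$, then a posteriori the set of cluster centres differs from $S$ by $o(K_n)$ points. In particular,*

$$n(\mathbf p)\sim K_n=\Big\{\frac{q(q+1)c_*\kappa^2}{2(1-\alpha)}\,\frac n{\log n}\Big\}^{\tau}\int\Big(\frac{Ug^2}{\lambda_0}\Big)^{\tau}dy.$$

For $d=2,8,24$, let $\Lambda$ be the triangular, $E_8$ or Leech lattice, scaled to have covolume one. Its dual $\Lambda^*$ is isometric to $\Lambda$. Put $h_y=R^{-1}D(y)^{-1/d}$. Fix $\delta>0$ and a radius $L>0$ which is not the length of a vector of $\Lambda$. Call $y\in S$ *regular* if there are an orthogonal matrix $O$ and a bijection $y'\mapsto v$, from the points of $S$ within distance $Lh_y$ of $y$ onto $\{v\in\Lambda:|v|<L\}$, such that

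$$|y'-y-h_yOv|<\delta h_y,\qquad \Big|\frac{\mu\{y'\}}{g(y)h_y^d}-1\Big|<\delta.$$

THEOREM 1.2. *Assume* (A1)–(A3) *and let $d\in\{2,8,24\}$.*

(i) *$c_*=\sum_{v\in\Lambda\setminus\{0\}}|v|^{-2\beta}$.*

(ii) *For all $L$ and $\delta$ as above, the proportion of principal atoms that are regular tends to one a posteriori.*

(iii) *A posteriori, the distribution under Lebesgue measure of*

$$y\mapsto\frac{\lambda(y|\mu)-\lambda_0(y)}{\kappa g(y)h_y^{\beta}}$$

*converges weakly to that of $V(x)=\sum_{\theta\in\Lambda^*\setminus\{0\}}|\theta|^{-\beta}e^{2\pi i\theta\cdot x}$, with $x$ uniform on $\mathbb R^d/\Lambda$.*

REMARK 1. Theorem 1.2 uses the auxiliary functions that prove the universal optimality of $\Lambda$. They are due to Cohn, Kumar, Miller, Radchenko and Viazovska [7] for $d=8,24$, and to the recent preprint [19] for $d=2$. The statement needed is (13) below. Theorem 1.1 does not depend on it.

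REMARK 2. The posterior concentrates on a thin shell around the truth, and extra smoothness of $g$ does not improve the rate. The clusters do not reflect groups in the population. They are the nodes of an asymptotically optimal cubature rule for $g$.

**2. Basic tools.** The letter $C$ denotes constants that do not depend on $n$. The first result replaces the log likelihood by the energy $\mathcal E$, uniformly over all finite positive measures.

PROPOSITION 2.1. *For every $C_0>0$,*

$$\sup_{\mu:\,\mathcal E(\mu)\le C_0}\Big|\log\frac{L_n(\mu)}{L_n(g)}+\ell R^d\mathcal E(\mu)\Big|=o_P(\ell R^d).$$

*Moreover, with probability tending to one, $\log\{L_n(\mu)/L_n(g)\}\le-C_0\ell R^d/2$ for all $\mu$ with $\mathcal E(\mu)>C_0$.*

PROOF. We may condition on $n'$ and suppose that $|n'-n|\le C\sqrt n$. Let $\mathcal E(\mu)\le C_0$, and put $\Delta=\mu-g$ and $u=k*\Delta$. Then $\|u\|_2\le CR^{-\beta}$. Since $\Delta(\mathbb T)=\hat u(0)$ and $\mu\ge0$, the total variation of $\Delta$ is bounded. Hence

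$$\|u\|_\infty\le C\sum_\omega\min(R^{-\beta},|\hat k(\omega)|)\to0.$$

Write $\mathbb G(u)=\sum_i\{(u/\lambda_0)(X_i)-\int Uu\}$. Expanding the logarithm gives

$$\log\frac{L_n(\mu)}{L_n(g)}=\mathbb G(u)-\{\tfrac12+o(1)\}\sum_i(u/\lambda_0)^2(X_i)+O(\sqrt nR^{-\beta}).\tag{4}$$

The last term is negligible because $nR^{-2\beta}\asymp\ell R^d$.

Let $k_T$ be the part of the Fourier series of $k$ with $|\omega|>T$, and write $u=u_T+k_T*\Delta$. We have $\|k_T\|_2^2\le CT^{d-2\beta}$. Since $\beta>d$, the $k_T$ are uniformly bounded and uniformly Hölder. Bernstein's inequality and a union bound over a grid of polynomial size give

$$\begin{aligned}\sup_y|\mathbb G(k_T(\cdot-y))|&=O_P\big((nT^{d-2\beta}\log n)^{1/2}+\log n\big),\\ \sup_y\sum_ik_T(X_i-y)^2&=O_P(nT^{d-2\beta}+\log n).\end{aligned}\tag{5}$$

By Minkowski's inequality, the same bounds hold for $k_T*\Delta$, uniformly in $\mu$.

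For the linear term of (4), take $T^d=R^d\sqrt{\log n}$. The Cauchy–Schwarz inequality over the $O(T^d)$ low frequencies gives

$$\sup_\mu|\mathbb G(u_T)|=O_P\big(R^{-\beta}(nT^d)^{1/2}\big)=O_P\big(R^d(\log n)^{3/4}\big).$$

By (5), the high frequencies contribute $O_P(\ell R^d(T/R)^{d/2-\beta})$. Both terms are $o_P(\ell R^d)$.

For the quadratic term, take $T^d=n^{3/4}$. The functions $f=u_T/\lambda_0$ lie in a space of dimension $O(T^d)$ on which $\|f\|_\infty^2\le CT^d\int f^2f_0$. By the matrix Chernoff inequality ([23], Theorem 1.1), the ratio $\sum_if(X_i)^2/(n'\int f^2f_0)$ is within $\delta$ of one throughout this space, except with probability at most $CT^d\exp\{-\delta^2n/(CT^d)\}$. Since $q>2$,

$$nT^{d-2\beta}=n^{1-3(q-1)/4}=o(R^d).$$

So both $\sum_i(k_T*\Delta)^2(X_i)$ and $n\|k_T*\Delta\|_2^2$ are $o_P(R^d)$. It follows that $\sum_i(u/\lambda_0)^2(X_i)=nQ(\mu)+o_P(\ell R^d)$ uniformly, which proves the first assertion.

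If $\mathcal E(\mu)>C_0$, apply the first assertion at the point of the segment from $g$ to $\mu$ where $\mathcal E=C_0$, and use the concavity of $\log L_n$. □

REMARK 3. Proposition 2.1 implies that a nonparametric maximum likelihood estimator has $\mathcal E=o_P(1)$. By Theorem 1.1(ii), its loss is of strictly smaller order than that of a posterior draw.

The next result shows that the prior charges at least about $\ell$ per atom. To account for small jumps, define

$$a(s)=\min(1,s/s_n)I_{\{s\le R^{-d}\log n\}},\qquad b(s)=\{\min(1,ns)-s/s_n\}I_{\{s<s_n\}}.$$

For large $n$ these functions are nonnegative and $a+b\le1$. Let $A(\mu)$ and $B(\mu)$ be their sums over the jumps of $\mu$.

PROPOSITION 2.2. *There are a sequence $\ell'\sim\ell$ and a constant $b_0\ge0$, with $b_0>0$ when $\alpha<\tau$, such that for large $n$*

$$\int e^{\ell'A+b_0\ell B}\,d\Pi\le e^{2R^d}.$$

PROOF. By (A2), $\nu(a)=R^{d\alpha+o(1)}$ and $\nu(b)\le n^{\max(\alpha,0)+o(1)}$. Put $\ell'=\log\{R^d/\nu(a)\}$, so that $\ell'\sim\ell$. If $\alpha<\tau$, take $b_0>0$ so small that $e^{b_0\ell}\nu(b)\le R^d$ eventually. Otherwise take $b_0=0$. By convexity,

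$$e^{\ell'a+b_0\ell b}-1\le a(e^{\ell'}-1)+b(e^{b_0\ell}-1).$$

Now use $Ee^{N(f)}=\exp\nu(e^f-1)$. □

The third estimate is the matching lower bound on prior mass. Its proof is given in Section 5.

PROPOSITION 2.3. *For every $\delta>0$ and all large $n$,*

$$\Pi\{\mathcal E\le\bar D/q+\delta\}\ge\exp\{-(\bar D+\delta)\ell R^d\}.$$

**3. The variational problem.** We now minimize $\mathcal E(\mu)+R^{-d}\#S$. The method is to magnify the configuration around a uniformly chosen point, a device used by Sandier and Serfaty [22] for vortex systems.

3.1. *Stationary configurations.* Let $\xi$ be a stationary random measure on $\mathbb R^d$ with locally finite second moments and mean $\bar\xi$ per unit volume. Its spectral measure $\gamma$ is defined by $\operatorname{Var}\xi(\psi)=\int|\hat\psi|^2d\gamma$ for Schwartz functions $\psi$; see [9], Chapter 8. Set

$$W(\xi)=\int|\theta|^{-2\beta}\gamma(d\theta),$$

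which is infinite if $\gamma\{0\}>0$. Let $r(\xi)$ be the expected number of points of the support of $\xi$ in a unit cube.

LEMMA 3.1. *One has $0<c_*<\infty$. If $0<r(\xi)<\infty$, then $W(\xi)\ge c_*\bar\xi^{\,2}r(\xi)^{-q}$.*

PROOF. Finiteness is clear. Positivity is a known lower bound for cubature (compare [2]), and we recall the argument. If $P$ has $K$ atoms, integrate the Fejér kernel of order $J=\lceil(2K)^{1/d}\rceil$, evaluated at $x-x'$, against $P\otimes P$. Keeping only the diagonal gives $\sum_{|\omega|_\infty<J}|\hat P(\omega)|^2\ge J^d/K\ge2$. The sum in (3) is therefore at least $(\sqrt d\,J)^{-2\beta}$.

For the inequality, assume $\bar\xi=1$ and $W(\xi)<\infty$. Let $\chi\ge0$ be smooth and supported in a cube of side $1+\delta$, with integer translates that sum to one. For large $R$, define a random measure on $\mathbb T$ by

$$\mu_R(f)=R^{-d}\int f(x/R)\chi(x/R)\xi(dx).$$

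Let $M$ be its mass and $K$ its number of atoms. Then $EK\le r(\xi)(1+\delta)^dR^d$, and

$$E\hat\mu_R(\omega)=I_{\{\omega=0\}},\qquad\operatorname{Var}\hat\mu_R(\omega)=\int|\hat\chi(\omega+R\theta)|^2\gamma(d\theta).$$

In particular, $\operatorname{Var}M\le CR^{-2\beta}W(\xi)$, so $M\to1$ in $L^2$.

Consider the sum

$$\sum_{\omega\ne0}(|R\theta|/|\omega|)^{2\beta}|\hat\chi(\omega+R\theta)|^2.$$

It is bounded uniformly in $R$ and $\theta$, because $|R\theta|\le|\omega|(1+|\omega+R\theta|)$. For fixed $\theta\neq0$ its upper limit is at most $\sup_v\sum_\omega|\hat\chi(\omega+v)|^2$. This supremum is at most one, by Parseval's identity for the periodization of $\chi(x)e^{-2\pi iv\cdot x}$. Consequently,

$$\limsup_{R\to\infty}R^{2\beta}E\sum_{\omega\ne0}|\omega|^{-2\beta}|\hat\mu_R(\omega)|^2\le W(\xi).$$

By (3) and Hölder's inequality, the expectation is at least

$$c_*E[M^2K^{-q}I_{\{K>0\}}]\ge c_*(EM^{2\tau})^{1/\tau}(EK)^{-q}.$$

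Let $R\to\infty$ and then $\delta\to0$. □

3.2. *Local limits.* For a Schwartz function $\psi$, put $\psi_R(x)=R^d\psi(Rx)$. Measures on $\mathbb T$ are extended periodically, so $\psi_R*\sigma$ has Fourier coefficients $\hat\psi(\omega/R)\hat\sigma(\omega)$.

Call a deterministic sequence of finite measures $\mu_n$, with finite sets of atoms $S_n$, *admissible* if

$$\mathcal E(\mu_n)=O(1),\qquad\#S_n=O(R^d),\qquad\mu_n(\mathbb T\setminus S_n)\to0.$$

With $Z$ uniform on $\mathbb T$, define

$$\xi_n=\sum_{y\in S_n+\mathbb Z^d}R^d\mu_n\{y\}\,\delta_{R(y-Z)},\qquad\zeta_n=\sum_{y\in S_n+\mathbb Z^d}\delta_{R(y-Z)}.$$

These random measures have bounded intensities, so $(Z,\xi_n,\zeta_n)$ is tight for the vague topology.

PROPOSITION 3.2. *Suppose that, along a subsequence of an admissible sequence, $(Z,\xi_n,\zeta_n)$ converges in law to $(Z,\xi,\zeta)$. Let $(\xi^y,\zeta^y)$ have the conditional law of $(\xi,\zeta)$ given $Z=y$. For almost every $y$ this pair is stationary, $\xi^y$ has mean $g(y)$ and locally finite second moments, and $\operatorname{supp}\xi^y\subset\operatorname{supp}\zeta^y$. If $r(y)$ is the intensity of $\zeta^y$, then for continuous $f\ge0$, along the subsequence,*

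$$\liminf R^{-d}\sum_{y\in S_n}f(y)\ge\int fr\,dy,\tag{6}$$

$$\liminf\mathcal E(\mu_n)\ge\int w(y)W(\xi^y)\,dy.\tag{7}$$

PROOF. A fixed translation of $(\xi_n,\zeta_n)$ amounts to moving $Z$ by $O(1/R)$, which gives conditional stationarity. The inclusion of supports passes to the limit because $\zeta_n$ is integer valued. For (6), apply Fatou's lemma to $f(Z)\zeta_n(\phi)$, where $\phi$ is a continuous probability density with compact support.

Put $\Delta_n=\mu_n-g$. By (A1), $\sum_\omega(1+|\omega|)^{-2\beta}|\hat\Delta_n(\omega)|^2\le CR^{-2\beta}$. Hence

$$\|\psi_R*\Delta_n\|_2^2\le C\sup_\theta(R^{-1}+|\theta|)^{2\beta}|\hat\psi(\theta)|^2.\tag{8}$$

Also, jointly with the assumed convergence,

$$\psi_R*\Delta_n(Z)\to\psi*\xi(0)-g(Z)\hat\psi(0)\quad\text{in law}.\tag{9}$$

Indeed, the mass outside $S_n$ contributes $o(1)$ in $L^1$, and the tails of $\psi$ are controlled by the bounded intensity of $\xi_n$. From (8), (9) and Fatou's lemma,

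$$E|\psi*\xi(0)-g(Z)\hat\psi(0)|^2\le C\sup_\theta|\theta|^{2\beta}|\hat\psi(\theta)|^2.$$

Take $\psi$ to be a Gaussian density. This gives the finiteness of second moments. Letting its variance tend to infinity shows that, for almost every $y$, $\xi^y$ has mean $g(y)$ and its spectral measure $\gamma^y$ has no atom at zero.

Let $m$ be smooth and radial, with $0\le m\le1$ and compact support in $\mathbb R^d\setminus\{0\}$. Take $\hat\psi(\theta)=m(\theta)|\theta|^{-\beta}$, and let $M_R$ be the Fourier multiplier $m(\omega/R)$. The functions $v_n=\kappa^{-1}R^\beta k*\Delta_n$ are bounded in $L^2$, and (A1) gives $\|M_Rv_n-\psi_R*\Delta_n\|_2\to0$.

The operator $M_R$ is convolution with an integrable function at scale $1/R$. Since $\sqrt w$ is uniformly continuous, the commutator of $M_R$ with multiplication by $\sqrt w$ tends to zero in operator norm on $L^2$. Applying Parseval's identity and $1\ge m^2+(1-m)^2$ to $\sqrt w\,v_n$, we obtain

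$$\mathcal E(\mu_n)=\int wv_n^2\ge\int w|\psi_R*\Delta_n|^2+\int w|v_n-\psi_R*\Delta_n|^2-o(1).\tag{10}$$

By (9) and Fatou's lemma,

$$\liminf\int w|\psi_R*\Delta_n|^2\ge\int w(y)\int m(\theta)^2|\theta|^{-2\beta}\gamma^y(d\theta)\,dy.\tag{11}$$

Letting $m\uparrow1$ on $\mathbb R^d\setminus\{0\}$ proves (7). □

Put $F_*=(1+1/q)\bar D$. Call an admissible sequence *minimizing* if $\limsup\{\mathcal E(\mu_n)+R^{-d}\#S_n\}\le F_*$.

COROLLARY 3.3. *Every admissible sequence satisfies $\liminf\{\mathcal E(\mu_n)+R^{-d}\#S_n\}\ge F_*$. For a minimizing sequence, every limit in Proposition* 3.2 *has*

$$r(y)=D(y),\qquad W(\xi^y)=c_*g(y)^2D(y)^{-q}\quad\text{for almost every }y.\tag{12}$$

*In that case $\mathcal E(\mu_n)\to\bar D/q$ and $R^{-d}\sum_{y\in S_n}\delta_y\to D(y)dy$ weakly.*

PROOF. By Proposition 3.2 and Lemma 3.1, the lower limit along any convergent subsequence is at least $\int(c_*wg^2r^{-q}+r)\,dy$. For each $y$, the integrand has its unique minimum at $r=D(y)$, where its two terms equal $D(y)/q$ and $D(y)$. This proves the inequality and (12). For a minimizing sequence, both (7) and the case $f=1$ of (6) must then be equalities of limits. Weak convergence follows by applying (6) to $f$ and to $\|f\|_\infty-f$. □

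3.3. *Dimensions* 2, 8 *and* 24. Let $G_t(x)=e^{-\pi t|x|^2}$. We use the following result of [7] for $d=8,24$ and of [19] for $d=2$; see also [12], Proposition 4.1. For every $t>0$ there is a real, even Schwartz function $f_t$ such that

$$f_t\le G_t,\qquad\hat f_t\ge0,\qquad f_t=G_t\ \text{ on }\Lambda\setminus\{0\},\qquad\hat f_t=0\ \text{ on }\Lambda^*\setminus\{0\}.\tag{13}$$

PROPOSITION 3.4. *Let $d\in\{2,8,24\}$, $\bar\xi=1$ and $r(\xi)\le1$. Then*

$$W(\xi)\ge\sum_{\theta\in\Lambda^*\setminus\{0\}}|\theta|^{-2\beta}=c_*.$$

*If equality holds, then $\xi$ is almost surely the counting measure of an isometric copy of $\Lambda$.*

PROOF. Define the reduced second moment measure $\Gamma$ by

$$\Gamma(f)=E\sum_{x\in[0,1)^d}\sum_{x'}\xi\{x\}\xi\{x'\}f(x-x').$$

For Schwartz $f$, $\Gamma(f)=\hat f(0)+\int\hat f\,d\gamma$. By the Cauchy–Schwarz inequality, $\Gamma\{0\}\ge1/r(\xi)\ge1$. Hence (13) and Poisson summation give

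$$\Gamma(G_t)\ge\Gamma(f_t)+\{1-f_t(0)\}\Gamma\{0\}\ge\hat f_t(0)+1-f_t(0)=\sum_{v\in\Lambda}G_t(v).\tag{14}$$

With $u=1/t$, this is equivalent to

$$\int e^{-\pi u|\theta|^2}\gamma(d\theta)\ge\sum_{\theta\in\Lambda^*\setminus\{0\}}e^{-\pi u|\theta|^2}.$$

Integration against $u^{\beta-1}du$ proves the inequality for $W$.

Given $P$ as in (3), extend it periodically, dilate it by $K^{1/d}$, multiply its masses by $K$ and shift it uniformly. The result has $\bar\xi=r(\xi)=1$, and $W(\xi)$ is the quantity minimized in (3). So $c_*$ is at least the lattice sum. Lemma 3.1, applied to a uniform shift of $\Lambda$, gives the reverse inequality.

Suppose that $W(\xi)=c_*$. By continuity in $t$, equality holds in (14) for every $t$. By uniqueness of Laplace transforms, $\Gamma$ and the counting measure of $\Lambda$ have the same image under $x\mapsto|x|^2$. Thus $\Gamma\{0\}=1$, which forces $r(\xi)=1$ and all atoms to have mass one. Moreover, almost surely every distance between atoms is the length of a vector of $\Lambda$. Since $\gamma\{0\}=0$, the ergodic theorem shows that the atoms have density one almost surely.

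Multiply the inner product by $\sqrt3$ if $d=2$, and leave it unchanged otherwise. All squared distances are then even integers. By polarization, the differences of atoms generate an even integral lattice $\Lambda'$. One of its cosets contains a set of density one, so $\Lambda'$ has full rank and, in the original metric, covolume at most one.

An even lattice has Gram determinant at least $1$, and at least $3$ in rank two. Hence $\Lambda'$ has covolume exactly one. The points of the coset that are not atoms form a stationary set of density zero, which is almost surely empty. In particular, $\Lambda'$ has no vector of squared length $2$ when $d=24$. The even lattices of rank $2$ and determinant $3$, of rank $8$ and determinant $1$, and of rank $24$ and determinant $1$ without such vectors, are each unique up to isometry [8]. So $\Lambda'$ is isometric to $\Lambda$. □

REMARK 4. Inequality (14) is the linear programming bound of Cohn and Kumar [6], adapted to unequal masses. Petrache and Serfaty [20] used superposition of Gaussians to pass from universal optimality to Coulomb and Riesz energies. The integrality argument goes back to Cohn and Elkies [5], Section 8. Cohen, Cohn and Viazovska [4] use it for a related extremal problem for point processes.

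**4. Posterior analysis.** We first show that the posterior concentrates near the minimum of

$$F_n(\mu)=\mathcal E(\mu)+R^{-d}\{A(\mu)+b_0B(\mu)\}.$$

PROOF OF THEOREM 1.1. Propositions 2.1 and 2.3 give

$$\int\frac{L_n(\mu)}{L_n(g)}\Pi(d\mu)\ge\exp\{-(F_*+o_P(1))\ell R^d\}.\tag{15}$$

Fix $x>0$ and put $\ell''=\min(\ell,\ell')$. On $\{F_n>x\}$,

$$e^{-\ell R^d\mathcal E}\le e^{-x\ell''R^d}e^{\ell'A+b_0\ell B}.$$

Proposition 2.2, together with Proposition 2.1 for $C_0=2x$, now gives

$$\int_{\{F_n>x\}}\frac{L_n(\mu)}{L_n(g)}\Pi(d\mu)\le\exp\{-(x-o_P(1))\ell R^d\}.\tag{16}$$

By (15) and (16), there is a sequence $\delta_n\to0$ such that the posterior probability of $\{F_n\le F_*+\delta_n\}$ tends to one in probability. Any limit that holds along all sequences of discrete measures with $\limsup F_n(\mu_n)\le F_*$ holds uniformly on these sets, and therefore holds a posteriori.

Suppose first that $F_n(\mu_n)$ is bounded, and let $S_n$ be the principal atoms of $\mu_n$. The total mass is bounded, so only $o(R^d)$ jumps exceed $R^{-d}\log n$. Hence

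$$A(\mu_n)=\#S_n+s_n^{-1}\mu_n(\mathbb T\setminus S_n)+o(R^d).\tag{17}$$

It follows that $\mu_n(\mathbb T\setminus S_n)=O(1/\log n)$ and that the sequence is admissible. By Corollary 3.3, $\liminf_n\inf_\mu F_n(\mu)\ge F_*$. For $x<F_*$, the integral in (16) is thus eventually over the whole space. With (15) this proves (iii), because $F_*\ell R^d=(1-\alpha)K_n(\log n)/q$.

If $\limsup F_n(\mu_n)\le F_*$, then the sequence is minimizing by (17). Corollary 3.3 gives (i) and (ii).

For such a sequence, (17) and Corollary 3.3 also give $s_n^{-1}\mu_n(\mathbb T\setminus S_n)=o(R^d)$ and $b_0B(\mu_n)=o(R^d)$. When $\alpha<\tau$ we have $b_0>0$, and so

$$\sum_{y\notin S_n}\min(1,n\mu_n\{y\})=o(R^d).$$

Both $k$ and the total mass are bounded away from zero and infinity. Each $Y_i$ therefore selects a given atom of mass $s$ with probability between $s/C$ and $Cs$. Given $\mu_n$ and the data, with $n/2\le n'\le2n$, the expected number of selected atoms outside $S_n$ is $o(R^d)$. The expected number of unselected atoms in $S_n$ is at most $CR^de^{-ns_n/C}$, which tends to zero. This proves (iv). □

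PROOF OF THEOREM 1.2. Part (i) is contained in Proposition 3.4. As above, it suffices to prove (ii) and (iii) along a minimizing sequence, and we may assume convergence as in Proposition 3.2.

Apply Proposition 3.4 after rescaling, using (12). For almost every $y$, the measure $\xi^y$ puts mass $g(y)/D(y)$ on each point of an isometric copy of $D(y)^{-1/d}\Lambda$. The point process $\zeta^y$ contains this copy and has the same intensity $D(y)$. It is therefore the counting measure of the copy, with no multiple points.

Use Skorokhod's representation to make the convergence almost sure. Since $g$ and $D$ are continuous, every point of $\zeta$ in the open unit cube is then a limit of points of $\zeta_n$ that come from regular atoms. By Fatou's lemma,

$$\liminf R^{-d}\#\{\text{regular atoms}\}\ge\bar D=\lim R^{-d}\#S_n.$$

This proves (ii).

For (iii), equality in (7), together with (10) and (11), gives

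$$\limsup\int w|v_n-\psi_R*\Delta_n|^2\le\int w(y)\int\{1-m(\theta)^2\}|\theta|^{-2\beta}\gamma^y(d\theta)\,dy.$$

The right side tends to zero as $m\uparrow1$. By (9), the limit law of $(Z,v_n(Z))$ is thus obtained from that of $(Z,\psi*\xi(0))$ by letting $m\uparrow1$. By Poisson summation, $\psi*\xi(0)$ tends to $g(Z)D(Z)^{-\beta/d}V(x)$, where $x$ is the position of the origin relative to the rescaled lattice. By stationarity, this position is uniform given $Z$ and the orientation of the lattice. □

4.1. *Dirichlet process mixtures.* Take $U=1$, $n'=n$ and $\rho(s|y)=\eta(y)s^{-1}e^{-s}$, with $\eta$ bounded away from zero and infinity. Then $\alpha=0$, and $P=\mu/\mu(\mathbb T)$ is a Dirichlet process with parameter $\eta(y)dy$, independent of $\mu(\mathbb T)$.

The likelihood (2) factorizes, so the posterior of $(P,\mathbf Y)$ is that of the usual Dirichlet process mixture with kernel $k$. The total mass has a gamma posterior and equals $1+O_P(n^{-1/2})$. Since $n^{-1/2}=o(R^{-\beta})$, and the total mass changes the log marginal likelihood ratio by only $O(\log n)$, both theorems hold with $P$ in place of $\mu$.

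For example, let $d=2$ and let $k$ be the periodization of $(2\pi\sigma^2)^{-1}e^{-|x|/\sigma}$. Then $\beta=3$, $\kappa=(2\pi\sigma)^{-3}$ and $c_*=\pi^3\zeta(3)/9$, where $\zeta$ is here the Riemann zeta function. A posteriori,

$$n(\mathbf p)\sim\Big\{\frac{\zeta(3)}{96\pi^3\sigma^6}\,\frac n{\log n}\Big\}^{1/4}\int g^{1/2}f_0^{-1/4}\,dy,$$

and the cluster centres locally form a triangular lattice. Neither the base measure nor the concentration parameter appears.

4.2. *Generalized gamma and beta processes.* The generalized gamma measures of Brix [3] have $\rho(s|y)\propto\eta(y)s^{-1-\alpha}e^{-bs}$. With $\eta$ as above, they satisfy (A2) for every $\alpha<1$, including the stable and compound Poisson cases. Relative to the gamma process, the number of principal atoms is multiplied by $(1-\alpha)^{-\tau}$ and the loss by $(1-\alpha)^{1-\tau}$. By Theorem 1.1(iii), the Bayes factor between two such priors eventually favors the larger $\alpha$, whatever $g$ is. A smoothed beta process with constant concentration and the same $\eta$ has $\alpha=0$, and behaves to first order exactly as the gamma process does.

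REMARK 5. The results concern a periodic domain and a fixed kernel and Lévy measure. They do not cover Gaussian kernels, Pitman–Yor priors or a hyperprior on the total mass. Outside dimensions 2, 8 and 24, the local limits are minimizers of $W$ by (12), but we have not identified those minimizers.

**5. Proof of Proposition 2.3.** There is a conflict to resolve. To pay only $\ell$ per atom, the position and mass of each atom must be left free up to a relative error $n^{-o(1)}$. Errors of that size, and the small jumps, can create far more energy at low frequencies than is allowed. We remove this energy with a sparse grid of additional atoms. These are specified to polynomial accuracy, but they are too few to affect the price.

*Step 1. A template.* Choose $P$ in (3) whose value $c$ is close to $c_*$. Cover $\mathbb T$ by cubes $B_1,\dots,B_I$, obtained by slightly enlarging the cells of a fine grid, and regard each as a subset of $\mathbb R^d$. Let $(\chi_i)$ be a continuous partition of unity subordinate to these cubes, and let $D_i$ be the value of $D$ at the centre of $B_i$. Since $c_*wg^2D^{-q}=D/q$, the choices can be made so that

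$$\sum_iD_i|B_i|<\bar D+\frac\delta3,\qquad c\sum_iD_i^{-q}\int wg^2\chi_i<\frac{\bar D}q+\frac\delta2.\tag{18}$$

Let $P_i$ be the periodic extension of $P$, rescaled to have mass one and $D_i$ atoms per unit volume. Its Fourier expansion $\sum_\theta c_{i\theta}e^{2\pi i\theta\cdot x}$ has $c_{i0}=1$ and

$$\sum_{\theta\ne0}|\theta|^{-2\beta}|c_{i\theta}|^2=cD_i^{-q}.\tag{19}$$

Fix a small $\varepsilon>0$ such that every nonzero frequency of every $P_i$ has length greater than $2\varepsilon$. Then fix a small $t\in(0,\min g)$. Let $P_{i,R}$ be the image of $P_i$ under $x\mapsto x/R$, with masses multiplied by $R^{-d}$. The template is $\sum_i(g-t)\chi_iP_{i,R}$.

*Step 2. Approximating the template.* Put $\epsilon_n=(\log n)^{-3}$ and $s_0=\epsilon_nR^{-d}$. Write the restriction of $N$ to $\{s\ge s_0\}$ as a sum of independent Poisson random measures $N_0,\dots,N_I$, each with mean $\nu/(I+1)$ on that set. By (A2), $\nu\{s\ge s_0\}=o(R^d)$.

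For each atom $y$ of $P_{i,R}$ in $B_i$, let $s^*$ be its mass under $(g-t)\chi_iP_{i,R}$, and form the box

$$[s^*+s_0,\,s^*+2s_0]\times\{y':|y'-y|<\epsilon_n/R\}.$$

For each $i$ these boxes are eventually disjoint. Since $0\le s^*\le CR^{-d}$, each has $\nu$-measure $R^{-d(1-\alpha)+o(1)}=e^{-(1+o(1))\ell}$, uniformly. Let $E_1$ be the event that, for $1\le i\le I$, $N_i$ has one point in each of its boxes and no others. By (18),

$$\mathbb P(E_1)\ge\exp\{-(\bar D+\delta/3+o(1))\ell R^d\}.\tag{20}$$

Divide $\mathbb T$ into $\lceil R\rceil^d$ equal cubes. Let $E_2$ be the event that the jumps smaller than $s_0$ put mass at most $R^{-d}/\log n$ in each cube. If $M$ is this mass for one cube, then

$$Ee^{M/s_0}\le\exp\Big\{2s_0^{-1}R^{-d}\sup_y\int_0^{s_0}s\rho(s|y)\,ds\Big\}=\exp\{R^{-d(1-\alpha)+o(1)}\}\le2.$$

Hence $\mathbb P(E_2^c)\le2\lceil R\rceil^de^{-(\log n)^2}\to0$. The events $E_1$ and $E_2$ are independent.

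Let $\mu'$ be the part of $\mu$ formed by the small jumps and by $N_1,\dots,N_I$. All the following estimates are uniform on $E_1\cap E_2$. Every ball of radius $1/R$ has $\mu'$-mass at most $CR^{-d}$. By uniform continuity of $g$ and the $\chi_i$, for each Schwartz $\psi$ we have, uniformly in $y$,

$$\psi_R*\mu'(y)=\{g(y)-t\}\sum_i\chi_i(y)(\psi*P_i)(Ry)+o(1).\tag{24}$$

*Step 3. Cancelling the low frequencies.* Take a real, even Schwartz function $\phi$ with $0\le\hat\phi\le1$, such that $\hat\phi=1$ on $\{|\theta|\le\varepsilon\}$ and $\hat\phi=0$ on $\{|\theta|\ge2\varepsilon\}$. Then $\phi*P_i=1$. By (24), the trigonometric polynomial $H=\phi_R*(g-\mu')$ converges uniformly to $t$. With $J=\lceil4\varepsilon R\rceil$, define the eventually positive measure

$$\mu''=J^{-d}\sum_{z\in J^{-1}\mathbb Z^d/\mathbb Z^d}H(z)\delta_z.$$

For $|\omega|\le\varepsilon R$,

$$\hat\mu''(\omega)=\sum_{j\in\mathbb Z^d}\hat H(\omega+Jj)=\hat H(\omega)=\hat g(\omega)-\hat\mu'(\omega).$$

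Thus $\mu'+\mu''-g$ has no frequencies in this ball.

Let $E_3$ be the event that $N_0$ has one point in each of the $J^d$ boxes

$$[J^{-d}H(z),\,J^{-d}H(z)+n^{-2}]\times\{y:|y-z|<n^{-2}\},$$

and no others. These boxes eventually lie in $\{s\ge s_0\}$ and have $\nu$-measure at least $n^{-C}$, with $C$ depending only on $d$ and $\alpha$. Since $N_0$ is independent of $\mu'$, for large $n$

$$\mathbb P(E_3|\mu')\ge\exp(-C_1\varepsilon^d\ell R^d),$$

where $C_1$ depends only on $d,\alpha,\beta$. Choose $\varepsilon$ with $C_1\varepsilon^d<\delta/3$. By (20), $E_1\cap E_2\cap E_3$ then has probability at least $\exp\{-(\bar D+\delta)\ell R^d\}$ for large $n$.

By (A1), $\|k(\cdot-y)-k(\cdot-z)\|_2\le C|y-z|^{1/2}$. On this event, therefore,

$$\|k*(\mu-\mu'-\mu'')\|_2=O(1/n)=o(R^{-\beta}).$$

It remains to bound $\mathcal E(\mu'+\mu'')$.

*Step 4. The energy.* Put $\sigma=\mu'-g$. By Step 3, the multiplier $1-\hat\phi(2\omega/R)$ leaves $\sigma+\mu''$ unchanged. Apply it to $\kappa^{-1}R^\beta k*\mu''$ and to $\kappa^{-1}R^\beta k*\sigma$ separately.

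The sequence $\hat\mu''$ is $J$-periodic, and its sum of squared moduli over a period is $J^{-d}\sum_zH(z)^2\le4t^2$. Hence

$$R^{2\beta}\sum_{|\omega|>\varepsilon R/2}|\hat k(\omega)|^2|\hat\mu''(\omega)|^2\le Ct^2\varepsilon^{-2\beta},$$

with $C$ independent of $t$ and $\varepsilon$.

For $\sigma$, fix a large $T$ and split the multiplier as $m(\omega/R)+\{1-\hat\phi(\omega/(TR))\}$, where $m(\theta)=\hat\phi(\theta/T)-\hat\phi(2\theta)$. The local mass bound of Step 2 and Parseval's identity give, for every $\omega_0\in\mathbb Z^d$,

$$\sum_{|\omega-\omega_0|\le\varepsilon R}|\hat\sigma(\omega)|^2\le\big\|\,|\phi_R|*|\sigma|\,\big\|_2^2\le C_\varepsilon.$$

Covering $\{|\omega|>T\varepsilon R\}$ by such balls shows that the second part has squared $L^2$ norm at most $C'_\varepsilon T^{d-2\beta}$.

By (A1), the first part equals $\psi_R*\sigma+o(1)$ in $L^2$, where $\hat\psi(\theta)=m(\theta)|\theta|^{-\beta}$. Since $\hat\psi(0)=0$, we have $\psi_R*g\to0$ uniformly. So (24) and Jensen's inequality give

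$$\int w|\psi_R*\sigma|^2\le\sum_i\int w(y)g(y)^2\chi_i(y)|(\psi*P_i)(Ry)|^2dy+o(1).$$

The function $\psi*P_i$ is continuous and periodic. By (19) and $|m|\le1$, its mean square is at most $cD_i^{-q}$. By periodic averaging and (18), the upper limit of the right side is at most $\bar D/q+\delta/2$.

Combining these bounds and letting $T\to\infty$, we find that, uniformly on $E_1\cap E_2\cap E_3$,

$$\limsup\mathcal E(\mu)^{1/2}\le(\bar D/q+\delta/2)^{1/2}+Ct\varepsilon^{-\beta}.$$

For $t$ small enough, the right side is less than $(\bar D/q+\delta)^{1/2}$. □
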